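# Values of irrational forms at integer matrices of determinant one

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove a quantitative Oppenheim theorem on $\mathrm{SL}_n(\mathbb Z)$ for forms of every degree $d\ge2$. Let $F$ be a nonsingular irrational form in the matrix entries which changes sign on the singular matrices, and let $n$ be large in terms of $d$. Then the number of $\gamma\in \mathrm{SL}_n(\mathbb Z)$ of norm at most $T$ with $a<F(\gamma)\le b$ is asymptotic to a positive multiple of $(b-a)T^{n^2-n-d}$. Neither a Diophantine condition nor a symmetry of $F$ is assumed. For positive forms, the remainder in the count of solutions of $F(\gamma)\le T^d$ is $o(T^{n^2-n-d})$ exactly when $F$ is irrational, and the gaps between values then tend to zero. In particular, for large $n$ we find all pairs of base points at which the remainder in the hyperbolic lattice point problem for $\mathrm{SL}_n(\mathbb Z)$ has its largest order.

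## 1. Introduction and results

Let $\mathcal M$ be the space of real $n\times n$ matrices, with $\|x\|^2=\sum x_{ij}^2$. Put

$$G=\mathrm{SL}_n(\mathbb R),\qquad \Gamma=\mathrm{SL}_n(\mathbb Z),\qquad \kappa=n(n-1).$$

The ball $\|x\|\le T$ contains about $T^\kappa$ points of $\Gamma$. After division by $T$ they accumulate on the cone $\mathcal M_0$ of singular matrices. Let $\nu_s$ be the surface measure on $\{\det x=s\}$ divided by $\zeta(2)\cdots\zeta(n)\,\|\nabla\det x\|$, and put $\nu=\nu_0$.

Let $F$ be a real form of degree $d\ge2$ on $\mathcal M$. We call $F$ *irrational* if it is not proportional to a form with integer coefficients. We call it *indefinite* if it takes both signs on $\mathcal M_0$, and *positive* if $F>0$ on $\mathcal M_0\setminus\{0\}$. Its rank $\operatorname{rk}F$ is the codimension of the complex variety $\{\nabla F=0\}$. Our standing hypothesis is

$$\operatorname{rk}F\ge c_d\,n,\qquad c_d=(25d)^{d+2}.\tag{1.1}$$

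A nonsingular form has rank $n^2$, so it satisfies (1.1) once $n\ge c_d$. All results of this section follow from Theorem 2.1 below.

THEOREM 1.1. *Let $F$ be irrational and satisfy* (1.1), *and let $\Omega$ be the unit ball of a norm on $\mathcal M$. There is $\lambda=\lambda(F,\Omega)\ge0$ such that, for all $a<b$,*

$$\#\{\gamma\in\Gamma\cap T\Omega:\ a<F(\gamma)\le b\}=\big(\lambda(b-a)+o(1)\big)\,T^{\kappa-d},\qquad T\to\infty.\tag{1.2}$$

*We have $\lambda>0$ if and only if $F$ is indefinite. In that case $F(\Gamma)$ is dense in $\mathbb R$.*

For quadratic forms on $\mathbb Z^N$, density of values is the Oppenheim conjecture, proved by Margulis [Ma]. The asymptotic formula is due to Eskin, Margulis and Mozes [EMM]. Much less is known when the variables lie on a variety. Sargent [Sa] treated linear forms on quadrics, and Chow [Ch] linear forms on cubic hypersurfaces. Gorodnik and Weiss [GW] counted unimodular frames whose Gram matrix under an irrational quadratic form lies in a bounded set. Ghosh, Gorodnik and Nevo [GGN] considered generic polynomial maps on homogeneous varieties. In a related direction, Kim and Oh [KO] counted values of the determinant on Diophantine lattices.

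The dynamical methods in these papers need a large group preserving the polynomial, while our $F$ usually has only finitely many symmetries. Birch's method [Bi] does not apply to the pair $(\det,F)$, because the determinant has degree $n$ and rank 4. We know of no earlier result giving (1.2) for all nonsingular irrational forms, even when $d=2$.

*Positive forms and gaps.* For positive $F$ put

$$\Delta_F(T)=\#\{\gamma\in\Gamma:\ F(\gamma)\le T^d\}-\nu\{F\le1\}\,T^\kappa .$$

THEOREM 1.2. *Let $F$ be positive and satisfy* (1.1). *Then $\Delta_F(T)=O(T^{\kappa-d})$. Moreover, $\Delta_F(T)=o(T^{\kappa-d})$ if and only if $F$ is irrational.*

COROLLARY 1.3. *If $F$ is positive, irrational and satisfies* (1.1), *the gaps between consecutive elements of $F(\Gamma)$ tend to zero.*

For quadratic forms on $\mathbb Z^N$, the statement about gaps was conjectured by Davenport and Lewis. It was proved, together with the corresponding remainder estimate, by Bentkus and Götze [BG] for $N\ge9$ and by Götze [G] for $N\ge5$.

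*The hyperbolic lattice point problem.* For $g_1,g_2\in G$ write $\Delta(T;g_1,g_2)$ for $\Delta_F(T)$ with $F(x)=\|g_1^{-1}xg_2\|^2$.

COROLLARY 1.4. *Let $n\ge c_2$. Then $\Delta(T;g_1,g_2)=O(T^{\kappa-2})$ for all $g_1,g_2$. The remainder fails to be $o(T^{\kappa-2})$ precisely when $g_1g_1^{\top}$ and $g_2g_2^{\top}$ are both proportional to rational matrices.*

Duke, Rudnick and Sarnak [DRS] obtained $O(T^{\kappa-\eta+\varepsilon})$ with $\eta=1/(n+1)$. After an improvement by Gorodnik, Nevo and Yehoshua, Blomer and Lutsko [BL] reached $\eta=1+2^{-1/2}+O(1/n)$. Chatzakos, Dimakis and Katsivelos [CDK] obtained $\eta=2$ for almost all pairs when $n\ge4$. They also showed that the remainder is not $o(T^{\kappa-2})$ for $g_1=g_2=1$.

We have not optimized $c_d$, and the method does not reach small $n$. The $o$-terms come without a rate.

There are four steps in the proof.

(1) We write $\gamma=\delta y$, where $\delta\in\Gamma$ is short and is found by lattice reduction. For $\delta$ the determinant condition can be dropped at small cost. For $y$ it plays no role, since after differencing we keep at most half of the rows.

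(2) This bounds the trigonometric sum over $\Gamma$ by multilinear sums in unrestricted variables. These satisfy a multiplicative inequality relating two frequencies.

(3) The inequality forces large values to occur in short, widely separated clusters. This gives an $L^1$ bound of the correct order.

(4) For irrational forms the sum tends to zero at nonzero frequencies. Here we use excursions into the cusp to find long integer lines in $\Gamma$.

The multiplicative inequality for quadratic sums, the clustering argument, and its combination with a qualitative decay statement come from [BG]. Rydin Myerson [RM] proved inequalities of this kind in higher degree. Factorization of group elements as a source of bilinear structure was used by Bourgain and Kontorovich [BK].

Section 2 states Theorem 2.1 and deduces the results above. Section 3 proves it from the results of later sections. Sections 4–6 contain steps (1)–(3), and Section 7 contains step (4). Section 8, which is independent of the others, collects counting lemmas.

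We write $e(x)=\exp(2\pi ix)$, and $\langle x\rangle$ for the distance from $x$ to $\mathbb Z$. The sphere $\mathbb S$ consists of the unit row vectors in $\mathbb R^n$. For $w\in C_c^\infty(\mathcal M)$, a form $P$ and $T\ge1$, put

$$S(P;T)=T^{-\kappa}\sum_{\gamma\in\Gamma}w(\gamma/T)\,e(P(\gamma)),\qquad S(t)=S(tF;T).$$

Implied constants may depend on $n$, $F$ and $w$. By (8.3), $S(P;T)\ll1$.

## 2. The main result: Deduction of the theorems of Section 1

THEOREM 2.1. *Assume* (1.1). *Let $w\in C_c^\infty(\mathcal M)$ be nonnegative, with $\int w\,d\nu>0$. Then the image of $w\,d\nu$ under $F$ has a bounded continuous density $f_w$, and*

$$\mathcal R(T):=\sup_{s\in\mathbb R}\Big|T^{-\kappa}\sum_{F(\gamma)\le sT^d}w(\gamma/T)-\int_{-\infty}^sf_w(u)\,du\Big|\ll T^{-d}.$$

*If $F$ is irrational, then $\mathcal R(T)=o(T^{-d})$.*

*Proof of Theorem* 1.1. Choose $w$ with $\mathbf 1_\Omega\le w\le\mathbf 1_{(1+\varepsilon)\Omega}$. Theorem 2.1 at $s=aT^{-d}$ and $s=bT^{-d}$ gives

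$$\sum_{a<F(\gamma)\le b}w(\gamma/T)=\big(f_w(0)(b-a)+o(1)\big)T^{\kappa-d}.$$

Let $N(T)$ be the left side of (1.2) divided by $(b-a)T^{\kappa-d}$. Then

$$\limsup N(T)\le f_w(0)\le(1+\varepsilon)^{\kappa-d}\liminf N(T).$$

Letting $\varepsilon\to0$ proves (1.2), with $\lambda$ independent of $a,b$. Also, $\lambda>0$ if and only if $f_w(0)>0$.

If $F$ is not indefinite, $f_w$ vanishes on a half-line ending at $0$, so $f_w(0)=0$.

Let $F$ be indefinite. The matrices of rank $n-1$ form a connected manifold, dense in $\mathcal M_0$, on which $\nu$ has a positive smooth density. On this manifold $F$ is analytic and takes both signs. Hence the closures of $\{F>0\}$ and $\{F<0\}$ cover it and have a common point. By homogeneity we may take that point in the interior of $\Omega$.

In a small chart around it, take a cylinder of parallel segments leading from $\{F<-c\}$ to $\{F>c\}$, for some $c>0$. Since $F$ is Lipschitz, for small $\eta$ each segment meets $\{|F|\le\eta\}$ in length $\gg\eta$. Thus $\int_{-\eta}^\eta f_w\gg\eta$, and $f_w(0)>0$. □

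*Proof of Theorem* 1.2. The matrices $\gamma/\|\gamma\|$ accumulate only on $\mathcal M_0$. So $F(\gamma)\gg\|\gamma\|^d$ with finitely many exceptions. Apply Theorem 2.1 with $s=1$ and with $w=1$ on a large ball. This gives the $O$-bound, and the $o$-bound for irrational $F$.

If $F$ is not irrational, then $F(\Gamma)\subset c\mathbb Z$ for some $c>0$. As $T^d$ runs between consecutive multiples of $c$, the count is constant and the main term changes by $\asymp T^{\kappa-d}$. □

*Proof of Corollaries* 1.3 *and* 1.4. For irrational $F$ and fixed $\varepsilon>0$, Theorem 1.2 gives $\asymp\varepsilon s^{\kappa/d-1}$ solutions of $s<F(\gamma)\le s+\varepsilon$ for large $s$. This proves Corollary 1.3.

The form in Corollary 1.4 is nonsingular, with matrix $(g_1g_1^\top)^{-1}\otimes g_2g_2^\top$. This is proportional to a rational matrix if and only if both factors are. □

## 3. Proof of Theorem 2.1

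Put $J(u)=\int w\,e(uF)\,d\nu$. We use three results proved later. Lemma 8.2 gives

$$S(uT^{-d})=J(u)+O\big((1+|u|)^{4n^2}T^{-n/3}\big).\tag{3.1}$$

Theorem 6.1 gives

$$S(t)\ll(T^d|t|)^{-40dn}+t^4,\qquad 0<|t|\le1,\tag{3.2}$$

and, for every interval $I$ of length at most 1,

$$\int_I|S(t)|\,dt\ll T^{-d}\sup_I|S|^{1/2}.\tag{3.3}$$

If $F$ is irrational, then $tF$ has an irrational coefficient for every $t\ne0$. Theorem 7.1 and compactness then give

$$\lim_{T\to\infty}\ \sup_{\varepsilon\le|t|\le R}|S(t)|=0,\qquad 0<\varepsilon<R.\tag{3.4}$$

Letting $T\to\infty$ in (3.1) and (3.2), we obtain $J(u)\ll(1+|u|)^{-40dn}$. So $f_w$ exists and is bounded and continuous.

Put $\alpha=S(0)/J(0)=1+O(T^{-n/3})$ and $\mathcal E(u)=S(uT^{-d})-\alpha J(u)$. Let $0<\varepsilon<1\le R$. By Esseen's smoothing inequality,

$$\mathcal R(T)\ll T^{-n/3}+\frac1{RT^d}+\int_{|u|\le RT^d}|\mathcal E(u)|\,\frac{du}{|u|}.$$

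Set $u_0=T^{1/(20n)}$. We have $\mathcal E(0)=0$, and (3.1) for the weight $Fw$ gives $\mathcal E'(u)\ll(1+|u|)^{4n^2}T^{-n/3}$. So the range $|u|\le u_0$ contributes

$$\ll u_0^{4n^2+1}T^{-n/3}\le T^{-n/8}\le T^{-2d}.$$

For $|u|>u_0$, the term $\alpha J$ contributes $\ll u_0^{-40dn}=T^{-2d}$.

It remains to integrate $|S(t)|/|t|$ over $u_0T^{-d}\le|t|\le R$. By (3.2), the part with $|t|\le T^{-d/2}$ is $\ll T^{-2d}$.

For $T^{-d/2}\le|t|\le1$, (3.2) gives $S(t)\ll t^4$. By (3.3), a dyadic range $|t|\asymp x$ then contributes $\ll xT^{-d}$. The ranges below $\varepsilon$ therefore contribute $\ll\varepsilon T^{-d}$.

Applying (3.3) once more on $\varepsilon\le|t|\le R$, we arrive at

$$T^d\mathcal R(T)\ll T^{-d}+R^{-1}+\varepsilon+R\varepsilon^{-1}\sup_{\varepsilon\le|t|\le R}|S(t)|^{1/2}.$$

The choice $R=1$, $\varepsilon=1/2$ gives the $O$-bound. For irrational $F$, let $T\to\infty$ using (3.4), and then let $\varepsilon\to0$ and $R\to\infty$. □

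## 4. A multiplicative inequality for multilinear sums

A *Gaussian of scale* $H\ge1$ will mean a random integer with law $p_H(x)$ proportional to $\exp(-\pi x^2/H^2)$. By Poisson summation,

$$0<\widehat p_H(\theta)\le1,\qquad \widehat p_H(\theta)\asymp\exp(-\pi H^2\langle\theta\rangle^2).\tag{4.1}$$

Let $M(x_1,\dots,x_r)$ be a real multilinear form. Let all coordinates of the vectors $x_i$ be independent Gaussians, the coordinate $\iota$ having scale $H_\iota$. Put $\mathbf H=(H_\iota)$ and

$$\beta_{\mathbf H}(M)=\mathbb E\,e(M(x_1,\dots,x_r)).$$

Averaging over $x_1$ first shows that $0<\beta_{\mathbf H}(M)\le1$.

Part (ii) of the next lemma is a multilinear version of inequality (3.12) of [BG]. Its proof adapts Lovett's proof [Lo] of the subadditivity of analytic rank.

LEMMA 4.1. *The following hold, with constants depending only on the number of coordinates.*

(i) *If $1\le H'_\iota\le H_\iota$ for all $\iota$, then $\beta_{\mathbf H}(M)\ll\beta_{\mathbf H'}(M)$.*

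(ii) *If $1\le H'_\iota\le H_\iota/2$ for all $\iota$, then $\beta_{\mathbf H}(M)\,\beta_{\mathbf H}(M')\ll\beta_{\mathbf H'}(M-M')$.*

(iii) *If $P(x_1,\dots,x_r)$ is a real polynomial of total degree at most $r$ with multilinear part $M$, then $|\mathbb E\,e(P)|^{2^r}\le\beta_{\mathbf H}(M)$.*

*Proof.* Let $\mu$ be a product of finite positive measures $\mu_\iota$ on $\mathbb Z$ with $|\widehat\mu_\iota|\le C_\iota\widehat p_{H'_\iota}$. Let $\Psi$ be affine in each $x_i$, with multilinear part $M$. We claim that

$$\Big|\int e(\Psi)\,d\mu\Big|\le\beta_{\mathbf H'}(M)\prod_\iota C_\iota.\tag{4.2}$$

Write $\Psi=x_1\cdot\Lambda+\Psi_0$, where $\Lambda$ and $\Psi_0$ do not involve $x_1$. Integrate over $x_1$, take absolute values, and use the bound on $\widehat\mu_\iota$. At the cost of the corresponding factors $C_\iota$, this makes $x_1$ Gaussian and deletes $\Psi_0$. Doing the same for $x_2,\dots,x_r$ leaves only $M$, and proves (4.2).

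Part (i) follows from (4.1) and (4.2).

The product in (ii) is the sum over $x$ and $z$ of $e(M(x)-M'(x+z))$, with a weight $p_H(x)p_H(x+z)$ in each coordinate. For fixed $z$, the phase has multilinear part $M-M'$. We have $x^2+(x+z)^2=2(x+z/2)^2+z^2/2$. By Poisson summation, the Fourier transform of this weight in $x$ is therefore

$$\ll H^{-1}\exp(-\pi z^2/(2H^2))\,\widehat p_{H'}(\theta).$$

Apply (4.2) and sum over $z$.

For (iii), apply the Cauchy–Schwarz inequality once in each $x_i$. Every monomial of $P-M$ omits some $x_i$ and so cancels. We obtain

$$|\mathbb E\,e(P)|^{2^r}\le\mathbb E\,e\big(M(x_1-x_1',\dots,x_r-x_r')\big),$$

where the $x_i'$ are independent copies. Now use (4.2) and $\widehat p_H^{\,2}\le\widehat p_H$. □

*The form attached to $F$.* Let $\Phi(Z_1,\dots,Z_d)=\partial_{Z_1}\cdots\partial_{Z_d}F$ be the polar form of $F$. Put $m=\lfloor n/(2d)\rfloor\ge n/(3d)$. From now on $M$ is the $2d$-linear form

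$$M(X,Y)=\Phi(X_1Y_1,\dots,X_dY_d),\tag{4.3}$$

where each $X_i$ is an $n\times m$ matrix and each $Y_i$ is an $m\times n$ matrix.

The *geometric rank* $\operatorname{gr}\Psi$ of a multilinear form [KMZ] is the codimension of the complex variety $\{\Psi(x_1,\dots,x_{r-1},\cdot)=0\}$. It does not depend on which variable is left free. Indeed, fixing all variables but two gives a matrix. With either of the two left free, the codimension is $\min_j(j+\operatorname{codim}\{\text{rank}=j\})$.

LEMMA 4.2. *Under* (1.1), *$\rho:=\operatorname{gr}M\ge2560\cdot2^dd^2n$.*

*Proof.* Intersecting a complex cone with a linear subspace cannot increase its codimension. Restricting to $Z_1=\dots=Z_{d-1}$, as in [Bi], we get $\operatorname{gr}\Phi\ge\operatorname{rk}F$.

We replace the variables $Z_i$ by $X_iY_i$ one at a time. Write the current form as $\Psi=\operatorname{tr}(ZN(u))$, where $u$ denotes the other variables. The new form is $\Psi'=\operatorname{tr}(XYN(u))$. Let $b_j$ be the codimension of the cone $\{\operatorname{rank}N(u)\le j\}$. Leaving $Y$ free gives the equation $N(u)X=0$, so

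$$\operatorname{gr}\Psi'\ge\min_j\,(b_j+jm).$$

Each component of that cone contains $0$ and is mapped by $N$ into a variety of dimension at most $2nj$. The fibre over $0$ thus has codimension at most $2nj$ in the component. Hence

$$\operatorname{gr}\Psi\le b_j+2nj\le6d\,(b_j+jm).$$

After $d$ replacements, $\rho\ge(6d)^{-d}c_dn=625\,d^2(25/6)^dn$. This suffices since $d\ge2$. □

LEMMA 4.3. *Let $\Psi$ be a real multilinear map in $r$ vector variables, whose complex zero set $Z$ has codimension $\rho\ge1$. Then $|\Psi|^{-s}$ is locally integrable on the real points for $0<s<\rho/r$.*

*Proof.* Let $Z_j$ be the set of solutions of $\Psi=0$ over $\mathbb C[t]/(t^j)$. By Mustață's theorem [Mu], the log canonical threshold of the ideal generated by the components of $\Psi$ equals $\inf_j j^{-1}\operatorname{codim}Z_j$.

We bound this by interpolation (compare [MZ]). Intersect the cone $Z_j$ with the space of polynomial vectors of degree less than $j'=\lceil j/r\rceil$. On the intersection, $\Psi(x(t))$ has degree less than $j$ and so vanishes identically. Evaluation at $j'$ distinct points is a linear isomorphism which takes the intersection into $Z^{j'}$. Thus $\operatorname{codim}Z_j\ge j'\rho$, and the threshold is at least $\rho/r$.

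Take a log resolution of the ideal over $\mathbb R$. In local coordinates, $|\Psi|$ and the Jacobian are comparable to $\prod|y_i|^{a_i}$ and $\prod|y_i|^{b_i}$. The bound on the threshold gives $b_i+1\ge a_i\rho/r$, and integrability follows. □

Number the columns of $X_1,\dots,X_d$ consecutively by $j=1,\dots,dm$. Number the rows of $Y_1,\dots,Y_d$ in the same way.

LEMMA 4.4. *Let $Q\ge1$. Give column $j$ the scale $H_j\ge Q$ and row $j$ the scale $U_j\ge Q^2$, where $H_jU_j=T_0$ for all $j$. If $|\tau|T_0^d=Q$, then $\beta(\tau M)\ll Q^{-\rho/(4d)}$.*

*Proof.* We may take $Q$ large. Let $x$ denote the variables other than $Y_d$, with each coordinate divided by its scale. Let $\Psi=(\Psi_\iota)$ be the gradient of $M$ in $Y_d$. Averaging over $Y_d$ gives

$$\beta(\tau M)\ll\mathbb E\exp\Big(-\pi\sum_\iota U_\iota^2\big\langle Q\Psi_\iota(x)/U_\iota\big\rangle^2\Big).$$

The event $|x|>\log Q$ has probability $O(Q^{-\rho})$. Outside it, $|Q\Psi_\iota/U_\iota|\le1/2$, so the integrand equals $\exp(-\pi Q^2|\Psi(x)|^2)$. This is $O(Q^{-\rho})$ unless $|\Psi(x)|\le Q^{-1/2}$.

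The point $x$ lies on a grid of mesh at most $1/Q$, and its probability is at most the volume of a cell. On the cells of the remaining points, $|\Psi|\le2Q^{-1/2}$. By Lemma 4.3 and homogeneity, these cells have total volume $\ll Q^{-s/2}(\log Q)^{O(1)}$ for every $s<\rho/(2d-1)$. Choose $s>\rho/(2d)$. □

## 5. Factorization of unimodular matrices

In Sections 5–7 we assume that $w$ is supported in $\|x\|\le1$. This is achieved by multiplying $T$ by a constant.

For an invertible matrix $g$, let $v(g)$ be the last row of $g^{-1}$, and put $\theta(g)=v(g)/|v(g)|\in\mathbb S$. Then

$$v(hg)=v(g)h^{-1},\qquad|\theta(g)g|=|v(g)|^{-1}.$$

For $\xi\in\mathbb S$ and $L\ge1$, let $A=A(\xi,L)\in G$ be the symmetric matrix with eigenvalue $L^{1-n}$ on $\xi$ and $L$ on $\xi^\perp$.

*Localization.* Fix a smooth function $\omega\ge0$ which vanishes on $(-\infty,1/2]$ and has $\omega(1)>0$. For $\xi,\zeta\in\mathbb S$ put

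$$\mathcal K_L(\xi,\zeta)=L^\kappa\,\omega\big(\xi\cdot\zeta A/|\zeta A|\big).$$

This depends only on the angle $\phi$ between $\xi$ and $\zeta$. For $\phi<\pi/2$ the argument of $\omega$ is $(1+L^{2n}\tan^2\phi)^{-1/2}$. So $\mathcal K_L$ is supported in $|\xi-\zeta|\le2L^{-n}$, and $C_L\int\mathcal K_L\,d\xi=1$ for some $C_L\asymp1$.

Fix $\chi\in C_c^\infty(\mathcal M)$ with $\chi=1$ on $\|x\|\le4$. For a form $P$ define

$$S_\xi=T^{-\kappa}\sum_{\gamma\in\Gamma}\mathcal K_L(\xi,\theta(\gamma))\,\chi(LA^{-1}\gamma/T)\,w(\gamma/T)\,e(P(\gamma)).\tag{5.1}$$

Suppose that $\mathcal K_L(\xi,\theta(\gamma))\ne0$, $\|\gamma\|\le T$ and $|v(\gamma)|\ge L^n/T$. Then $|\xi\gamma|\le3L^{-n}T$. Hence $\|A^{-1}\gamma\|\le4T/L$, and the factor $\chi$ equals 1. By (8.4), only $O(T^\kappa(L/T)^{n/2})$ matrices with $\|\gamma\|\le T$ have $|v(\gamma)|<L^n/T$. Therefore

$$S(P;T)=C_L\int_{\mathbb S}S_\xi\,d\xi+O\big((L/T)^{n/2}\big).\tag{5.2}$$

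Substituting $z=A^{-1}\gamma$ gives

$$S_\xi=(L/T)^\kappa\sum_{z\in A^{-1}\Gamma}W_\xi(\theta(z),Lz/T)\,e(P(Az)),\tag{5.3}$$

where $W_\xi(\zeta,x)=\omega(\xi\cdot\zeta)\chi(x)w(Ax/L)$. The matrix $A/L$ has operator norm 1. So $W_\xi$ has bounded support and bounded derivatives of each order, uniformly in $\xi$ and $L$. By (8.3), $S_\xi\ll1$ uniformly.

*Scales.* Let $2\le K\le T^{1/4}$ and $L=K^2$. Let $\mathcal D$ be the set of matrices $D=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$ whose entries are powers of 2 with

$$K\ge\lambda_1\ge\dots\ge\lambda_n\ge K^{-1},\qquad C^{-1}\le\det D\le1.$$

Here $C\ge2$ is a sufficiently large constant. There are $O((\log K)^n)$ such matrices. For $D\in\mathcal D$ put

$$H_j=2L\lambda_j,\qquad U_j=CT/(L\lambda_j).\tag{5.4}$$

Let $\beta_D(t)$ be $\beta(tM)$, with scale $H_j$ for column $j$ and $U_j$ for row $j$. Put $\varphi_D=\beta_D^{2^{-d-1}}$.

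LEMMA 5.1. *For all real $t$,*

$$S(t)\ll K^{-n}+K^{2n}\sum_{D\in\mathcal D}\varphi_D(t).$$

*Proof.* Take $P=tF$. The error in (5.2) is $O(K^{-n})$.

*Reduction.* Call $\xi$ *good* if the lattice $A^{-1}\mathbb Z^n$ has a Minkowski reduced basis with all lengths in $[2/K,K]$. Otherwise, by transference, this lattice or its dual $A\mathbb Z^n$ has a nonzero vector of length at most $\varepsilon$, where $\varepsilon\asymp1/K$.

If $|A^{-1}x|\le\varepsilon$, then $|x|\le\varepsilon L$ and $|\xi x|\le\varepsilon L^{1-n}$. If $|Ax|\le\varepsilon$, then $|x|\le\varepsilon L^{n-1}$, and $x$ is within $\varepsilon/L$ of the line through $\xi$. So the points which are not good have measure

$$\ll\sum_{0<|x|\le\varepsilon L}\frac{\varepsilon L^{1-n}}{|x|}+\sum_{0<|x|\le\varepsilon L^{n-1}}\Big(\frac{\varepsilon}{L|x|}\Big)^{n-1}\ll K^{-n}.$$

Since $S_\xi\ll1$, we may discard them.

For good $\xi$, order the reduced basis by decreasing length and change a sign if necessary. Round the lengths down to powers of 2. This gives

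$$A^{-1}\delta=hD,\qquad\delta\in\Gamma,\quad D\in\mathcal D,$$

where the columns of $h$ have length in $[1,2)$ and $\|h^{-1}\|\ll1$. We fix a measurable choice of $(\delta,D)$.

Column $j$ of $\delta=AhD$ has length at most $H_j$. Moreover,

$$D\delta^{-1}=h^{-1}A^{-1}=L^{n-1}(h^{-1}\xi^\top)\,\xi+O(L^{-1}).$$

So the longest row of $D\delta^{-1}$ determines $\pm\xi$ to within $O(L^{-n})$. Each pair $(\delta,D)$ therefore arises from a set of $\xi$ of measure $O(L^{-\kappa})$.

*Separation of variables.* Put $z=hDy$ in (5.3), with $y\in\Gamma$. Then $Az=\delta y$. On the support of the weight, the rows of $y$ satisfy $|y_j|\le U_j$.

As $h$ and $h^{-1}$ are bounded, the weight is a uniformly smooth, boundedly supported function of $(\theta(Dy),LDy/T)$. Extend it to $\mathbb R^n\times\mathcal M$ with the same properties and apply Fourier inversion. We obtain

$$S_\xi\ll\int|B_{D,\eta}(\delta)|\,(1+|\eta|)^{-2n^2}d\eta,$$

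$$B_{D,\eta}(X)=(L/T)^\kappa\sum_{y\in\Gamma,\ |y_j|\le U_j}b_{D,\eta}(y)\,e(tF(Xy)).$$

The coefficients $b_{D,\eta}(y)$ have modulus 1 and do not depend on $\xi$.

Integrate over the good $\xi$. Enlarge the sum over $\delta$ to all integer matrices $X$ whose column $j$ has length at most $H_j$. There are $\asymp L^{n^2}$ of these, and $n^2-\kappa=n$. Hence

$$S(t)\ll K^{-n}+L^n\sum_{D\in\mathcal D}\sup_\eta\ \mathbb E_X|B_{D,\eta}(X)|,\tag{5.5}$$

where column $j$ of $X$ is Gaussian of scale $H_j$.

*Differencing.* Write $B=B_{D,\eta}$. Then

$$\mathbb E_X|B(X)|^2\le(L/T)^{2\kappa}\sum_{y,y'}\big|\mathbb E_X\,e\big(tF(Xy)-tF(Xy')\big)\big|.$$

Split the first $dm$ columns of $X$ into blocks $X_1,\dots,X_d$. Split the first $dm$ rows of $y$ and of $y'$ into blocks $Y_i$ and $Y_i'$. Condition on the remaining columns of $X$.

As a polynomial in $X_1,\dots,X_d$, the phase has multilinear part $tM(X,Y)-tM(X,Y')$. By Lemma 4.1(iii), the inner average has modulus at most $f(Y,Y')^{2^{-d}}$, where

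$$f(Y,Y')=\mathbb E_X\,e\big(tM(X,Y)-tM(X,Y')\big)\in(0,1].$$

This depends only on the first $dm\le n/2$ rows of $y$ and $y'$. Apply Lemma 8.3 in $y$ and in $y'$, and then Jensen's inequality:

$$\mathbb E_X|B(X)|^2\ll\big(\mathbb E_{Y,Y'}f^{2^{1-d}}\big)^{1/2}\le\big(\mathbb E_{Y,Y'}f\big)^{2^{-d}}.$$

For each $X$ we have $0<\mathbb E_Y\,e(tM)\le1$. Hence

$$\mathbb E_{Y,Y'}f=\mathbb E_X\big(\mathbb E_Y\,e(tM)\big)^2\le\beta_D(t).$$

Thus $\mathbb E_X|B(X)|\ll\varphi_D(t)$, and the lemma follows from (5.5). □

## 6. Large values and the integration in $t$

THEOREM 6.1. *Under* (1.1), *the estimates* (3.2) *and* (3.3) *hold.*

*Proof.* Let $2\le K\le T^{1/4}$ and $Q=K^{1/(40d)}$. We first show that, for some constant $C_0$, all $D\in\mathcal D$ and all real $t$,

$$\varphi_D(t)\,\varphi_D(t+\tau)\le C_0^2K^{-8n}\qquad\text{if}\quad QT^{-d}\le|\tau|\le K^{-5d}.\tag{6.1}$$

Put $T_0=(Q/|\tau|)^{1/d}$, so that $K^5\le T_0\le T$. Take the scales $H_j'=L\lambda_j$ and $U_j'=T_0/H_j'$. By (5.4),

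$$K\le H_j'=H_j/2\le K^3,\qquad K^2\le U_j'\le U_j/2.$$

Lemmas 4.1(ii), 4.4 and 4.2 give

$$\beta_D(t)\,\beta_D(t+\tau)\ll Q^{-\rho/(4d)}\le K^{-2^{d+4}n},$$

which is (6.1).

Let $\mathcal L_D=\{t:\varphi_D(t)>C_0K^{-4n}\}$. By Lemma 5.1, $|S(t)|\le C_1K^{-n}$ outside the union of these sets. By (6.1), the part of $\mathcal L_D$ in any interval of length $K^{-5d}$ has diameter at most $QT^{-d}$. So, for an interval $I$ of length at most 1,

$$\operatorname{meas}\{t\in I:|S(t)|>C_1K^{-n}\}\ll(\log K)^nK^{5d}QT^{-d}\ll K^{6d}T^{-d}.$$

For $K>T^{1/4}$ the final bound is trivial. Since $n\ge12d$ and $S\ll1$, it follows that

$$\operatorname{meas}\{t\in I:|S(t)|>\eta\}\ll\eta^{-1/2}T^{-d}\qquad\text{for all }\eta>0.$$

Integrating over $0<\eta\le\sup_I|S|$ proves (3.3).

For (3.2), take $K=\min\{(T^d|t|)^{40d},\,|t|^{-1/(5d)}\}$. As $n\ge20d$, it suffices to show that $S(t)\ll K^{-n}$. This is trivial if $K<2$.

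If $K\ge2$, then $K\le T^{1/5}$ and $QT^{-d}\le|t|\le K^{-5d}$. Apply (6.1) to the frequencies $0$ and $t$. Since $\varphi_D(0)=1$, we get $\varphi_D(t)\ll K^{-8n}$. Lemma 5.1 finishes the proof. □

## 7. Decay of the sums for irrational forms

The factor $K^{2n}$ prevents Lemma 5.1 from detecting an irrational perturbation of small rank. The following argument has no such loss and needs no rank hypothesis.

THEOREM 7.1. *Let $n\ge2d\ge4$. Let $P_j$ be real forms of degree $d$ converging to a form $P$ with at least one irrational coefficient. If $T_j\to\infty$, then $S(P_j;T_j)\to0$.*

*Proof.* Let $\mu_j$ be the complex measure on $\mathbb S$ obtained by placing, for each $\gamma$, the mass $T_j^{-\kappa}w(\gamma/T_j)e(P_j(\gamma))$ at $\theta(\gamma)$. These measures have bounded total variation. It suffices to show that every weak limit $\mu$ is zero. Pass to a subsequence converging to $\mu$.

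For fixed $L$ and $\xi$, the factor $\chi$ in (5.1) has no effect in the limit, by (8.4). So the sums $S_\xi$ formed with $P_j$ and $T_j$ converge to

$$g_L(\xi)=\int\mathcal K_L(\xi,\zeta)\,d\mu(\zeta).$$

These functions are uniformly bounded, and $C_L\mathcal K_L$ is an approximate identity. Hence $\mu$ has a bounded density, to which $C_Lg_L$ converges at every Lebesgue point. It is enough to prove that

$$\liminf_{L\to\infty}|g_L(\xi)|=0\qquad\text{for almost every }\xi.\tag{7.1}$$

*Two properties of almost every $\xi$.* Let $\Phi_j$ and $\Phi$ now be the polar forms of $P_j$ and $P$. Choose a $\mathbb Q$-linear map $\ell:\mathbb R\to\mathbb Q$ which vanishes at 1 but not on every coefficient of $P$. Applying $\ell$ to the coefficients of $\Phi$ gives a form $\Phi^\ell\ne0$.

Let $\mathcal O$ be the set of linearly independent tuples of columns $(a_1,\dots,a_d)$ for which $\Phi^\ell(a_1y_1,\dots,a_dy_d)$ is a nonzero form in the rows $y_i$. This set is Zariski open and invariant under scaling. It is nonempty because matrices of rank one span $\mathcal M$.

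(a) *Some tuple in $\mathcal O$ satisfies $\xi a_1=\dots=\xi a_d=0$.*

Indeed, projecting $b_1,\dots,b_d$ onto $\xi^\perp$ defines an analytic surjection from the connected manifold $\mathbb S\times(\mathbb R^n)^d$ onto $(\mathbb R^n)^d$. So the preimage of the complement of $\mathcal O$ is null, and Fubini's theorem applies.

(b) *For every $L_0$, the set $\{A(\xi,L)^{-1}\Gamma:L\ge L_0\}$ is dense in $G/\Gamma$.*

To see this, write $A=k^{-1}A_Lk$. Here $A_L=\operatorname{diag}(L,\dots,L,L^{1-n})$, and $k\in \mathrm{SO}(n)$ has last row $\xi$. By Moore's ergodicity theorem, every tail of the orbit $A_L^{-1}g\Gamma$ is dense for almost all $g$. If the last row of $p\in G$ is proportional to $(0,\dots,0,1)$, then $A_L^{-1}pA_L$ converges in $G$. So the property depends only on the direction of the last row of $g$. This gives (b).

*An excursion into the cusp.* Fix $\xi$ satisfying (a) and (b). Fix $h_*\in G$ whose columns $d+1,\dots,2d$ are $a_1,\dots,a_d$. Constants may now depend on $h_*$.

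Let $N\ge2$. Let $D=\operatorname{diag}(\lambda_i)\in G$ have its first $d$ entries equal to $N^2\lambda$ and the others equal to $\lambda>0$. By (b), there are arbitrarily large $L$ with

$$A^{-1}\delta=hD,\qquad\delta\in\Gamma,$$

and with $h$ as close to $h_*$ as we wish.

Let $\delta_i$ be column $d+i$ of $\delta$. The matrix $A/L$ has operator norm 1 and fixes $a_i$. So $\delta_i/(\lambda L)$ is close to $a_i$, and we may assume that $(\delta_1,\dots,\delta_d)\in\mathcal O$. We show that for every such $L$,

$$g_L(\xi)\ll N^{-2^{-d}}.\tag{7.2}$$

Since $N$ is arbitrary, this proves (7.1).

Write $W(z)$ for the weight in (5.3), and put $z=hDy$ there. For $q\in\mathbb Z^d$ let $u_q=1+\sum_iq_iE_{d+i,i}\in\Gamma$, where the $E_{ij}$ are the matrix units. Replacing $y$ by $u_qy$ multiplies $z$ on the left by

$$g=hDu_qD^{-1}h^{-1}=1+O(|q|/N^2).$$

We have $W(gz)-W(z)\ll\|g-1\|$. By (8.3), this difference is nonzero for only $O((T_j/L)^\kappa)$ values of $y$. Averaging over independent Gaussians $q_i$ of scale $N$ therefore gives

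$$S_\xi=(L/T_j)^\kappa\sum_{y\in\Gamma}W(hDy)\ \mathbb E_q\,e\Big(P_j\Big(\delta y+\sum_{i\le d}q_i\delta_iy_i\Big)\Big)+O(N^{-1}).$$

The coefficient of $q_1\cdots q_d$ in the phase is $\psi_j(Y)=\Phi_j(\delta_1y_1,\dots,\delta_dy_d)$. The rows of $y$ satisfy $|y_i|\le U_i$, with nondecreasing $U_i\asymp T_j/(L\lambda_i)$. For large $j$, Lemmas 4.1(iii) and 8.3 and Jensen's inequality give

$$S_\xi\ll N^{-1}+\Big(\mathbb E_q\,\mathbb E_Y\,e\big(q_1\cdots q_d\,\psi_j(Y)\big)\Big)^{2^{-d}},\tag{7.3}$$

where $y_i$ is Gaussian of scale $U_i$.

Fix an integer $r\ne0$. We claim that $\mathbb E_Y\,e(r\psi_j)\to0$. By Lemma 4.1(i), we may lower the scales of $y_2,\dots,y_d$ to a fixed $B$. Since $U_1\to\infty$, (4.1) shows that the average over $y_1$ tends to zero unless the linear form

$$y_1\mapsto r\,\Phi(\delta_1y_1,\dots,\delta_dy_d)$$

has integer coefficients. In that case $\Phi^\ell(\delta_1y_1,\dots,\delta_dy_d)$ vanishes identically in $y_1$. As $(\delta_i)\in\mathcal O$, this is a nontrivial polynomial condition on $y_2,\dots,y_d$. It has probability $O(1/B)$. Letting $B\to\infty$ proves the claim.

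Finally, $q_1\cdots q_d=0$ has probability $O(1/N)$. Letting $j\to\infty$ in (7.3) gives (7.2). □

## 8. Volumes and counting lemmas

Write $x=(x',x_n)$, where $x_n$ is the last column. Then $\det x=v\,x_n$, where the row $v$ of cofactors depends only on $x'$. On $G$ this is the row $v$ of Section 5. We have

$$\int f\,d\nu_s=\frac1{\zeta(2)\cdots\zeta(n)}\int\frac{dx'}{|v|}\int_{v^\perp}f\big(x',\,y+sv^\top/|v|^2\big)\,dy.\tag{8.1}$$

By the Minkowski–Siegel volume formula, $dg=d\nu_1$ is the Haar measure for which $\Gamma$ has covolume 1. By scaling,

$$\int_Gf(g/T)\,dg=T^\kappa\int f\,d\nu_{T^{-n}}.\tag{8.2}$$

The number $|v|$ is the product of the distances from each column of $x'$ to the span of the earlier columns. These spans have codimension at least 2. Hence $|v|^{-3/2}$ is locally integrable in $x'$.

LEMMA 8.1. *Uniformly in $h\in G$ and $T,V>0$,*

$$\#\{\gamma\in\Gamma:\|h\gamma\|\le T\}\ll T^\kappa,\tag{8.3}$$

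$$\#\{\gamma\in\Gamma:\|\gamma\|\le T,\ |v(\gamma)|\le V\}\ll T^\kappa(V/T^{n-1})^{1/2}.\tag{8.4}$$

*Proof.* By (8.1), the unit ball has $\nu_s$-measure $O(1)$, uniformly in $s$. Its part with $|v|\le\varepsilon$ has measure $O(\varepsilon^{1/2})$.

Let $\mathcal U$ be a small fixed neighbourhood of 1 in $G$. The sets $h\gamma\,\mathcal U$ are disjoint, and so are the sets $\mathcal U\gamma$. On each of them the norm changes by a factor at most 2. On $\mathcal U\gamma$ the same holds for $|v|$. Now compare volumes using (8.2). □

The next lemma is a smooth version of the spectral count in [DRS].

LEMMA 8.2. *Let $n\ge4$. For smooth $f$ supported in a fixed ball of $\mathcal M$, and $T\ge1$,*

$$T^{-\kappa}\sum_{\gamma\in\Gamma}f(\gamma/T)=\int f\,d\nu+O\big(T^{-n/3}\|f\|_{C^{4n^2}}\big).$$

*Proof.* Let $\pi$ be the representation of $G$ on the functions of mean zero in $L^2(\Gamma\backslash G)$. Its $\mathrm{SO}(n)$-finite matrix coefficients lie in $L^p(G)$ for every $p>2(n-1)$; see [Oh]. So $\pi^{\otimes n}$ has square integrable coefficients on a dense subspace, and embeds in a multiple of the regular representation.

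By the Kunze–Stein theorem [Co], all coefficients of such a representation lie in $L^{2+\varepsilon}$. Since $3(n-1)>2n$, every matrix coefficient of $\pi$ lies in $L^{3(n-1)}(G)$.

Put $f_T(g)=f(g/T)$. Let $\mathcal P$ be the $n^2$-th power of the sum of squares of a basis of the Lie algebra. It is elliptic, of order $2n^2>\dim G$, so it has a continuous, compactly supported parametrix. Using this on the left and on the right, we write $f_T$ as a sum of four convolutions $\phi*f'*\psi$. Here $\phi,\psi\in C_c(G)$ are fixed, and $f'$ is obtained from $f_T$ by applying at most $4n^2$ left or right invariant vector fields.

These vector fields are linear on $\mathcal M$. So $f'\ll\|f\|_{C^{4n^2}}$, and the support of $f'$ has volume $O(T^\kappa)$.

Put $\widetilde\phi(x)=\sum_\gamma\phi(\gamma x)$ and $\widetilde\psi(x)=\sum_\gamma\psi(x^{-1}\gamma)$. Unfolding gives

$$\sum_\gamma(\phi*f'*\psi)(\gamma)=\int_Gf'(g)\int_{\Gamma\backslash G}\widetilde\phi(x)\widetilde\psi(xg)\,dx\,dg.$$

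The inner integral is $\int\phi\int\psi$ plus a fixed matrix coefficient of $\pi$. The four constant terms add up to $\int f_T\,dg$. By Hölder's inequality, the remaining terms are $\ll T^{\kappa-n/3}\|f\|_{C^{4n^2}}$.

Finally, (8.1) gives

$$\Big|\int f\,d\nu_s-\int f\,d\nu\Big|\ll\|f\|_{C^1}\int_{\|x'\|\ll1}\min\{1,s/|v|\}\,\frac{dx'}{|v|}\ll s^{1/2}\|f\|_{C^1}.$$

Take $s=T^{-n}$ and use (8.2). □

The last lemma lets us treat the first rows of a unimodular matrix as free variables in upper bounds.

LEMMA 8.3. *Let $n\ge4$, $k\le n/2$ and $1\le U_1\le\dots\le U_n$. For every nonnegative function $f$ of $k$ integer rows,*

$$(U_1\cdots U_n)^{1-n}\sum_{y\in\Gamma,\ |y_i|\le U_i}f(y_1,\dots,y_k)\ll\big(\mathbb E f^2\big)^{1/2}.$$

*On the right, the entries of row $i$ are independent Gaussians of scale $U_i$.*

*Proof.* Let $V_i$ be the covolume of the lattice spanned by $y_1,\dots,y_i$, with $V_0=1$. Fix rows $y_1,\dots,y_{i-1}$ which obey the size conditions and form part of a basis of $\mathbb Z^n$. Summing over the rows $y_i$ which preserve these properties, we claim that

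$$\sum_{y_i}V_i^{-a}\ll U_i^{n-a}\,V_{i-1}^{-a}\tag{8.5}$$

for $a=1$ and all $i$, and for $a=2$ and $i\le n/2$.

Write $U=U_i$, $V=V_{i-1}$ and $j=n-i+1$. Project $\mathbb Z^n$ onto the orthogonal complement of the fixed rows. The image is a lattice of rank $j$ and covolume $1/V$. Its successive minima satisfy

$$1/V\ll\mu_1\le\dots\le\mu_j\le1,\qquad\mu_1\cdots\mu_j\asymp1/V.$$

It has $O(\prod_l(1+r/\mu_l))$ points of length at most $r$.

The row $y_i$ projects to a primitive vector $x$ with $|x|\le U$, and $V_i=V|x|$. The fixed rows have length at most $U$, so each $x$ has $O(U^{i-1}/V)$ admissible lifts. Thus (8.5) reduces to

$$\sum_x|x|^{-a}\ll U^{j-a}V.$$

Let $a=1$. At most two primitive vectors are shorter than $\mu_2$, and they contribute $O(V)$. If $j=1$, there are only these two. For $\mu_2\le r\le U$ there are $O(r^2U^{j-2}V)$ points of length at most $r$. Dyadic summation gives the bound.

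Let $a=2$. For $\mu_1\le r\le1$ there are $O(rV)$ points of length at most $r$, and for $r\ge1$ there are $O(r^jV)$. Since $j\ge3$, the sum is $\ll V^2+U^{j-2}V$. This suffices, because $V\le U^{i-1}\le U^{j-2}$. So (8.5) holds.

Let $c(Y)$ be the number of admissible $y\in\Gamma$ with first $k$ rows $Y$. Since $V_n=1$, (8.5) with $a=1$ gives

$$c(Y)\ll(U_{k+1}\cdots U_n)^{n-1}/V_k.$$

Then (8.5) with $a=2$ gives

$$\sum_Yc(Y)^2\ll(U_1\cdots U_n)^{2(n-1)}(U_1\cdots U_k)^{-n}.$$

Each admissible $Y$ has Gaussian probability $\gg(U_1\cdots U_k)^{-n}$. The lemma follows by the Cauchy–Schwarz inequality. □
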